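\documentclass[english]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Bethe--Sommerfeld without convexity]{A note on the Bethe--Sommerfeld conjecture for arbitrary elliptic symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35P05, 35J30, 47A10}
\keywords{periodic elliptic operators, spectral gaps, absolute continuity}

\begin{document}

\begin{abstract}
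We study the Bethe--Sommerfeld conjecture for the operators $P(D)+V$ on $\R^n$, $n\geq 2$, where $P$ is a real elliptic polynomial and $V$ is a smooth periodic potential. Earlier results require the levels of $P$ to be convex.

We prove the conjecture for every such $P$: the spectrum contains a half-line, on which it is purely absolutely continuous. If moreover $P$ has simple complex characteristics and $V$ is of Gevrey class, the whole spectrum is absolutely continuous.
\end{abstract}
\maketitle

\section{Introduction}

By the classical theory of Floquet and Bloch \cite{RS,Ku1}, the spectrum of a self-adjoint elliptic operator on $\R^n$ with periodic coefficients is a locally finite union of closed intervals, the \emph{bands}. The bounded components of its complement are the \emph{gaps}. A Schr\"odinger operator $-\Delta+V$ on the line has in general infinitely many gaps. The \emph{Bethe--Sommerfeld conjecture} predicts that there are only finitely many when $n\geq 2$. It was proved for $n=2$ in \cite{PoSk,DT}, for $n=3$ in \cite{Sk}, for $n=4$ in \cite{HM}, and in all dimensions, for smooth $V$, by Parnovski \cite{Pa}; see also Veliev \cite{Ve}.

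Much less is known when the Laplacian is replaced by another operator $P(D)$ of order $m$ with constant coefficients, where $D=-i\nabla$. Parnovski and Sobolev \cite{PS} treated the powers of the Laplacian. Shen \cite{Sh} treated homogeneous convex symbols, under restrictions relating the order to the dimension ($2m>n+1$ for bounded potentials). Ivrii \cite{Iv} needs no such restriction, but assumes that the energy surface is strongly convex. In \cite{PS,Iv}, which also allow perturbations of positive order, curvature is what keeps the resonant zones small. These results do not apply to non-convex symbols, nor to $\xi_1^4+\cdots+\xi_n^4$ when $n$ is large.

\medskip
We call a real polynomial $P$ of degree $m\geq 2$ \emph{elliptic} if its homogeneous part $p$ of degree $m$ is positive on $\R^n\setminus 0$. The problem solved in this note is the following.

\smallskip\noindent
{\bf Bethe--Sommerfeld conjecture for elliptic symbols:} \emph{Let $P$ be an elliptic polynomial on $\R^n$, $n\geq 2$, and let $V$ be a smooth real function, periodic with respect to a lattice. Does $P(D)+V$ have only finitely many gaps?}

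\smallskip
The answer is positive, whatever the shape of the levels of $P$.

\smallskip\noindent
{\bf Theorem \ref{thm:main}.} \emph{Let $n\geq 2$, let $P$ be elliptic of degree $m$, and let $V$ be real, periodic and of class $C^{s_0}$, where $s_0$ depends only on $n$ and $m$. Then the spectrum of $P(D)+V$ contains a half-line $[\lambda_0,+\infty)$, on which it is purely absolutely continuous.}

\smallskip
In other words, there are finitely many gaps and at most finitely many eigenvalues. For $-\Delta+V$ there is no eigenvalue at all, by a theorem of Thomas \cite{Th}, while some periodic elliptic operators of order four do have one \cite{Ku1}. We extend the theorem of Thomas to generic symbols, in all orders and dimensions.

\smallskip\noindent
{\bf Theorem \ref{thm:ac}.} \emph{Let $P$ be elliptic, and assume that there is $\eta\in\R^n$ such that $\nabla p(\xi+i\eta)\neq 0$ for all $\xi\in\R^n$. If $V$ is real, periodic and of Gevrey class, the spectrum of $P(D)+V$ is purely absolutely continuous.}

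\smallskip
The assumption on $p$ holds as soon as the complex projective hypersurface $\{dp=0\}$ is empty, that is, when $p$ defines a smooth hypersurface. We do not know whether the additional assumptions of Theorem \ref{thm:ac} can be removed.

\bigskip
Section 2 sets up the problem and gives two examples. Section 3 contains the new ingredient, Lemma \ref{lem:sep}: the integer points lying very near a level of $P$ fall into small and distant groups, uniformly as the level goes to infinity. Section 4 proves Theorem \ref{thm:main}. As in \cite{Ka,Ve,Iv}, we slide along one sheet of the Fermi surface until all the other sheets are avoided, but we need neither normal forms nor resonant zones. Section 5 proves Theorem \ref{thm:ac}.

\section{Spectral gaps and counter-examples}

Let $H:=P(D)+V$, with domain the Sobolev space $H^m(\R^n)$. A linear change of variables preserves all our assumptions, so we may take $2\pi\Z^n$ as the lattice of periods. We write
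$$
V(x)=\sum_{\theta\in\Z^n}v(\theta)e^{i\theta\cdot x},
$$
and we move the mean of $V$ into $P$, so that $v(0)=0$. The letters $C,c$ denote positive constants depending only on $P$ and $V$.

Let $W$ be the matrix $(v(\mu-\mu'))_{\mu,\mu'\in\Z^n}$. For $k\in\C^n$, consider the operator on $\ell^2(\Z^n)$
$$
H(k):=\mathrm{diag}\big(P(k+\mu)\big)_{\mu\in\Z^n}+W .
$$
It has compact resolvent for real $k$, and is then self-adjoint. We use the following standard facts, see \cite[Chapter 4]{Ku1} and \cite{Ku2}.
\begin{enumerate}
\item[(F1)] The spectrum of $H$ is the union of the spectra of the $H(k)$, $k\in\R^n$.
\item[(F2)] An eigenvalue of $H$ is an eigenvalue of $H(k)$ for every $k\in\C^n$.
\item[(F3)] The operator $H$ has no singular continuous spectrum.
\end{enumerate}

\medskip
A \emph{weight} is an even function $\omega\geq 1$ on $\Z^n$ such that $\omega(\theta+\theta')\leq\omega(\theta)\omega(\theta')$ and
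$$
M:=1+\sum_\theta\omega(\theta)|v(\theta)|<\infty .
$$
For a matrix $X$ whose rows and columns are indexed by subsets of $\Z^n$, let $\|X\|_\omega$ be the supremum of all row sums and column sums of the matrix $(\omega(\mu-\mu')|X_{\mu\mu'}|)$. This norm is submultiplicative, it bounds the operator norm $\|X\|$ on $\ell^2$, and $\|W\|_\omega\leq M$. Blocks of matrices are denoted by subscripts.

The following elementary lemma reduces everything to finite matrices.

\begin{lemma}\label{lem:schur}
Let $S\subset\Lambda\subset\Z^n$ with $S$ finite, and let $S':=\Lambda\setminus S$. Let $\Delta$ be the diagonal matrix with entries $\Delta_\mu:=P(k+\mu)-\lambda$, and assume that $|\Delta_\mu|\geq 2M$ on $S'$. Then $(\Delta+W)_{S'S'}$ has an inverse $G$, which satisfies
$$
\|G\|_\omega\leq 1/M \quad\mbox{and}\quad \|Gu\|\leq 2\|\Delta^{-1}u\| \mbox{ for } u\in\ell^2(S').
$$
The Schur complement
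$$
F:=(\Delta+W)_{SS}-W_{SS'}\,G\,W_{S'S}
$$
satisfies $\|F-\Delta_{SS}\|_\omega\leq 2M$. The operator $(H(k)-\lambda)_{\Lambda\Lambda}$ has a non-zero kernel if and only if $\det F=0$.
\end{lemma}

\begin{proof}
On $S'$ we have $\|\Delta^{-1}W\|_\omega\leq 1/2$, so $G=(\Id+\Delta^{-1}W)^{-1}\Delta^{-1}$ is given by a Neumann series. The estimates follow. The last assertion is obtained by eliminating the unknowns indexed by $S'$.
\end{proof}

\medskip
Ellipticity cannot simply be dropped from Theorem \ref{thm:main}. For the polynomial in a single variable $P(\xi)=\xi_1^2$ and $V=\cos x_1$, the spectrum is that of the Mathieu operator, which has infinitely many gaps \cite{RS}.

The next example shows what is lost with convexity. A point $\xi$ is said to be \emph{resonant} with $\theta\in\Z^n$ when $\theta\cdot\nabla P(\xi)$ is small. A strongly convex level touches an affine subspace at one point at most, and this is why resonances are confined in \cite{Pa,PS,Iv}.

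\begin{proposition}
Let $P(\xi)=(\xi_1^2+\xi_2^2-\xi_3^2)^2+\xi_3^4$. For each $\rho>0$, the plane $\{\xi_3=\rho\}$ contains a circle of radius $\rho$ along which $P=\rho^4$ and $\theta\cdot\nabla P=0$ for all $\theta\in\Z^2\times 0$.
\end{proposition}

\begin{proof}
On this plane, $P-\rho^4=(\xi_1^2+\xi_2^2-\rho^2)^2$.
\end{proof}

A resonant zone of an elliptic symbol can thus be as wide as the level itself. We will work instead with the values of $P$ at integer points.

\section{Integer points near large levels}

Let $\cR$ be the space of complex polynomials of degree less than $m$ in $n$ variables. Let
$$
N:=\dim\cR,\qquad A:=mN+2,\qquad B:=(A+1)^{N+1}.
$$
Every polynomial $\theta\mapsto P(\zeta+\theta)-\lambda$ belongs to $p+\cR$, but its coefficients are unbounded as $\zeta$ or $\lambda$ goes to infinity. The point of the next lemma is its uniformity with respect to these coefficients.

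For $p=|\xi|^2$, statements of this kind are due to Bourgain \cite{Bo}. Bambusi and Langella \cite{BL} obtained related partitions for symbols which are steep in the sense of Nekhoroshev. Our proof is different. It uses integer determinants, in the spirit of Bombieri and Pila \cite{BP}.

\begin{lemma}\label{lem:sep}
There is $L_*\geq 2$, depending only on $p$, with the following property. Let $Q\in p+\cR$ and let $L_*\leq L_0\leq L_1\leq\cdots\leq L_{N+1}$. Then there is $j\in\{0,\ldots,N\}$ such that, with $\ell:=L_j^A$, every $\theta\in\Z^n$ with $|\theta|\leq L_{j+1}$ and $|Q(\theta)|\leq L_{j+1}$ satisfies
\begin{equation}\label{eq:sep}
|Q(\theta)|\leq \ell^{m+1}\ \mbox{ if } |\theta|\leq\ell,
\qquad
\re Q(\theta)\geq|\theta|\ \mbox{ if } |\theta|>\ell .
\end{equation}
\end{lemma}

\begin{proof}
For $j=0,\ldots,N+1$, let
$$
Y_j:=\{\theta\in\Z^n:\ |\theta|\leq L_j,\ |Q(\theta)|\leq L_j\},
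$$
and let $I_j$ be the space of the elements of $\cR$ vanishing on $Y_j$. These $N+2$ subspaces of $\cR$ form a decreasing sequence, so $I_j=I_{j+1}$ for some $j\leq N$.

Consider the matrix $(\theta^\alpha)$, where $\theta\in Y_j$ and $|\alpha|<m$. Its entries are integers of modulus at most $L_j^{m-1}$. Let $t\leq N$ be its rank, and choose a non-zero minor of size $t$. This minor has modulus at least $1$. On $Y_j$ we have $|Q-p|\leq CL_j^m$. By Cramer's rule, there is $q\in\cR$ which agrees with $Q-p$ at the $t$ points indexing the rows of the minor, and whose coefficients have modulus at most
$$
C\,N!\,L_j^{mN}\leq L_j^{A-1},
$$
provided $L_*$ is large. If $Y_j$ is empty we take $q=0$.

Every row of the matrix is a linear combination of the $t$ chosen rows. Hence $Q-p-q$, which is an element of $\cR$, vanishes on all of $Y_j$. Since $I_j=I_{j+1}$, we get
$$
Q=p+q \quad\mbox{on } Y_{j+1}.
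$$
If $|\theta|\leq\ell$, then $|p(\theta)+q(\theta)|\leq C\ell^m\leq\ell^{m+1}$. If $|\theta|>\ell$, then $|q(\theta)|\leq N|\theta|^m/L_j$, and ellipticity gives $\re(p+q)(\theta)\geq c|\theta|^m\geq|\theta|$. In both cases we have used that $L_*$ is large.
\end{proof}

\begin{corollary}\label{cor:chain}
Let $Q\in p+\cR$ and $T\geq L_*$. Let $0=\theta_0,\theta_1,\ldots,\theta_K$ be integer points such that $|\theta_{i+1}-\theta_i|\leq T$ and $|Q(\theta_i)|\leq T$ for all $i$. Then $|\theta_K|\leq T^B$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:sep} with $L_0=T$ and $L_{j+1}=L_j^{A+1}$. Suppose that some $\theta_i$ lies outside the ball of radius $\ell$, and take the first one. Then $|\theta_i|\leq\ell+T\leq L_{j+1}$, so \eqref{eq:sep} gives $|Q(\theta_i)|>\ell\geq T$, a contradiction. Thus $|\theta_K|\leq\ell\leq T^B$.
\end{proof}

\section{Main result: High energies}

Our goal in this section is the following.

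\begin{theorem}\label{thm:main}
Let $n\geq 2$, let $P$ be elliptic of degree $m$, and let $V$ be real, periodic and of class $C^{s_0}$, where $s_0$ depends only on $n$ and $m$. Then the spectrum of $P(D)+V$ contains a half-line $[\lambda_0,+\infty)$, on which it is purely absolutely continuous.
\end{theorem}

We write $\lambda=\rho^m$, and $\rho$ is assumed to be large throughout. Lemma \ref{lem:base} selects a point of the level $\{P=\lambda\}$. Lemma \ref{lem:cross} shows that a band function crosses the value $\lambda$ near that point.

For a unit vector $\nu\in\R^n$, let $\pi_\nu$ be the orthogonal projection onto $\nu^\perp$.

\begin{lemma}\label{lem:base}
For every large $\rho$ there is $\xi_0\in\R^n$, with $P(\xi_0)=\lambda$, whose unit normal $\nu:=\nabla P(\xi_0)/|\nabla P(\xi_0)|$ has the following properties.
\begin{enumerate}
\item[(i)] $|\nu\cdot\theta|\geq c|\theta|^{-n}$ for all $\theta\in\Z^n\setminus 0$.
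\item[(ii)] If $\mu\in\Z^n\setminus 0$ and $|P(\xi_0+\mu)-\lambda|\leq\rho^{1/2}$, then
$|\pi_\nu\nabla P(\xi_0+\mu)|\geq c\rho^{m-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h:=1/\rho$ and $p_h(x):=h^mP(x/h)$. This is a polynomial in $(h,x)$, and $p_0=p$. The set $\Sigma:=\{p=1\}$ is a radial graph over the unit sphere, hence a compact connected real analytic hypersurface. Its Gauss map is onto. By Sard's theorem there is a unit vector $\nu_*$ such that both $\nu_*$ and $-\nu_*$ are regular values of the Gauss map. Let $x_0,\ldots,x_J$ be the points of $\Sigma$ with normal $\pm\nu_*$, the normal at $x_0$ being $\nu_*$. They are the zeros, for $(h,\nu)=(0,\nu_*)$, of the map
$$
\Phi_{h,\nu}(x):=(p_h(x)-1)\,\nu+\pi_\nu\nabla p_h(x).
$$
These zeros are non-degenerate. Indeed, a vector in the kernel of $d\Phi_{0,\nu_*}(x_i)$ is tangent to $\Sigma$ and lies in the kernel of the differential of the Gauss map.

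Fix a closed ball $\bB$ containing $\{|p_h-1|\leq 1/2\}$ in its interior for all small $h$. By the implicit function theorem and compactness, for $h$ small and $\nu$ near $\nu_*$, the zeros of $\Phi_{h,\nu}$ in $\bB$ are $J+1$ distinct points $x_i(h,\nu)$, smooth in $(h,\nu)$, and
\begin{equation}\label{eq:Phi}
|\Phi_{h,\nu}(x)|\geq c\min_i|x-x_i(h,\nu)| \quad\mbox{for } x\in\bB .
\end{equation}

For $i\geq 1$ let $a_i(h,\nu):=x_i(h,\nu)-x_0(h,\nu)$. The map $a_i(0,\cdot)$ is not constant on any open set. Suppose it were equal to a vector $a$, necessarily non-zero. Since $x_0(0,\cdot)$ is a local inverse of the Gauss map, we would have $p(x+a)=1$ for $x$ in an open subset of $\Sigma$, hence on all of $\Sigma$ by analyticity. Then $\Sigma+a\subset\Sigma$, which contradicts compactness.

Shrinking $J$ times, we find a closed coordinate cube $\cU$ of the sphere, near $\nu_*$, with the following property. For each $i\geq 1$, some component $b_i$ of $a_i$ has a partial derivative in $\nu$ which does not vanish on $\cU$ when $h=0$. The modulus of this derivative then lies between $c$ and $C$ for all small $h$.

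Let $0<\kappa<1$. Along each segment of $\cU$ in the corresponding coordinate direction, $\rho\, b_i(h,\cdot)$ is monotone, with speed between $c\rho$ and $C\rho$. Therefore the set of $\nu\in\cU$ for which $\rho\, b_i(h,\nu)$ is within $\kappa$ of an integer has measure at most $C\kappa$. The set of $\nu$ such that $|\nu\cdot\theta|<\kappa|\theta|^{-n}$ for some $\theta\in\Z^n\setminus 0$ has measure at most $C\kappa\sum|\theta|^{-n-1}\leq C\kappa$. Fix $\kappa$ small, independently of $\rho$, and choose $\nu\in\cU$ outside all these sets. Then $\xi_0:=\rho\, x_0(h,\nu)$ lies on $\{P=\lambda\}$, has normal $\nu$, and satisfies (i).

Let $\mu$ be as in (ii), and let $x:=(\xi_0+\mu)/\rho$. Then $|p_h(x)-1|\leq\rho^{-3/2}$, so $x\in\bB$. We have $|x-x_0(h,\nu)|\geq 1/\rho$, and for $i\geq 1$
$$
|x-x_i(h,\nu)|=|\mu-\rho\, a_i(h,\nu)|/\rho\geq\kappa/\rho .
$$
By \eqref{eq:Phi} we get $|\pi_\nu\nabla p_h(x)|\geq c/\rho$. Since $\nabla P(\rho x)=\rho^{m-1}\nabla p_h(x)$, this is (ii).
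\end{proof}

We now fix the regularity of $V$. Let
$$
\varepsilon:=\frac{1}{2(n+2)(B+2)},\qquad s:=\frac{n+m+2}{\varepsilon},\qquad s_0:=s+n+1 .
$$
When $V$ is of class $C^{s_0}$, the function $\omega(\theta):=(1+|\theta|)^s$ is a weight.

\begin{lemma}\label{lem:cross}
For every large $\rho$ there are $k_0,k_1\in\R^n$ such that $\lambda$ is an eigenvalue of $H(k_0)$ and is not an eigenvalue of $H(k_1)$.
\end{lemma}

By (F1), (F2) and (F3), Theorem \ref{thm:main} follows from Lemma \ref{lem:cross}.

\begin{proof}[Proof of Lemma \ref{lem:cross}]
Take $\xi_0$ and $\nu$ from Lemma \ref{lem:base}, and write $\pi:=\pi_\nu$. Let
$$
L:=\rho^\varepsilon,\qquad T:=L^{n+2},\qquad r:=\rho^{1-m},
$$
so that
\begin{equation}\label{eq:scales}
T^{B+2}=\rho^{1/2},\qquad L^{2n}\leq T^2\leq\rho^{1/2},\qquad L^{-s}=\rho^{-n-m-2}.
\end{equation}
For $z\in\R^n$ with $|z|\leq r$, let $\Delta_\mu(z):=P(\xi_0+z+\mu)-\lambda$. Define
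$$
S:=\{\mu\in\Z^n:\ |\Delta_\mu(0)|\leq T\},\qquad S':=\Z^n\setminus S,\qquad g_\mu:=\nabla P(\xi_0+\mu).
$$
The set $S$ contains $0$. For $\mu\in S$, ellipticity and Euler's identity give $|\xi_0+\mu|\leq C\rho$ and $c\rho^{m-1}\leq|g_\mu|\leq C\rho^{m-1}$. In particular $S$ has at most $C\rho^n$ elements.

Treating separately the cases $|\xi|\leq C\rho$ and $|\xi|>C\rho$, ellipticity also gives
\begin{equation}\label{eq:grad}
|\nabla P(\xi')|\leq C\big(\rho^{m-1}+|P(\xi)-\lambda|/\rho\big)
\quad\mbox{for } \xi,\xi'\in\R^n,\ |\xi'-\xi|\leq 1 .
\end{equation}
It follows that
\begin{equation}\label{eq:half}
|\Delta_\mu(z)|\geq|\Delta_\mu(0)|/2\geq T/2 \quad\mbox{for } \mu\in S',\ |z|\leq r .
\end{equation}
Lemma \ref{lem:schur}, with $\Lambda=\Z^n$ and $k=\xi_0+z$, thus provides a self-adjoint operator $G(z)$ and a Hermitian matrix $F(z)$ for $|z|\leq r$. They are smooth in $z$, because the diagonal operators $(\partial^\alpha\Delta)\Delta^{-1}$ are bounded on $\ell^2(S')$.

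Join two points of $S$ when their distance is at most $L$, and call \emph{clusters} the connected components of this graph. Corollary \ref{cor:chain}, applied to $Q=P(\xi_0+\mu+\cdot)-\lambda$ with $\mu\in S$, shows that each cluster has diameter at most $T^B$. Let $F_\cC$ be the diagonal block of $F$ indexed by a cluster $\cC$, and let $F^0:=\bigoplus_\cC F_\cC$. The entries of $F-F^0$ connect points at distance greater than $L$. By Lemma \ref{lem:schur},
\begin{equation}\label{eq:off}
\|F(z)-F^0(z)\|\leq 2ML^{-s}=2M\rho^{-n-m-2}.
\end{equation}

\begin{claim}\label{claim:der}
Let $\cC$ be a cluster, $\mu\in\cC$, $|z|\leq r$, and let $w\in\R^n$ be a unit vector. Then
\begin{equation}\label{eq:der1}
\|\partial_wF_\cC(z)-(w\cdot g_\mu)\Id\|\leq C\rho^{m-1}T^{-2}.
\end{equation}
If moreover $|\pi g_\mu|<\rho^{m-1}/T$, then $\cC=\{\mu\}$ and
\begin{equation}\label{eq:der2}
|\partial_wF_\cC(z)-w\cdot g_\mu|\leq C\rho^{-1/2},\qquad
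|F_\cC(z)-\Delta_\mu(z)|\leq C\rho^{-1/2}.
\end{equation}
\end{claim}

\begin{proof}
Let $u$ be a unit vector supported in $\cC$, and let $y:=GW_{S'S}\,u$. Since $\partial_wG=-G(\partial_w\Delta)G$, we have
\begin{equation}\label{eq:form}
\langle\partial_wF\,u,u\rangle=
\sum_{\mu'\in\cC}\partial_w\Delta_{\mu'}\,|u_{\mu'}|^2+\sum_{\mu'\in S'}\partial_w\Delta_{\mu'}\,|y_{\mu'}|^2 .
\end{equation}
The first sum is $w\cdot g_\mu+O(\rho^{m-2}(\operatorname{diam}\cC+r))$. We have $\|y\|\leq 1$ and $\Delta y=W_{S'S}u-W_{S'S'}y$, so $\|\Delta y\|\leq 2M$. By \eqref{eq:grad}, the second sum has modulus at most
\begin{equation}\label{eq:second}
C\rho^{m-1}\|y\|^2+C/\rho .
\end{equation}
Lemma \ref{lem:schur} and \eqref{eq:half} give $\|y\|\leq 4M/T$. As $\operatorname{diam}\cC\leq T^B\leq\rho\,T^{-2}$, we obtain \eqref{eq:der1}.

Assume now that $|\pi g_\mu|<\rho^{m-1}/T$, so that $|g_\mu\cdot\nu|\geq c\rho^{m-1}$. Let $\theta\in\Z^n$ with $0<|\theta|\leq L$. By Taylor's formula and Lemma \ref{lem:base}(i),
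$$
|\Delta_{\mu+\theta}(0)|\geq c\rho^{m-1}L^{-n}-\rho^{m-1}L/T-C\rho^{m-2}L^2-T .
$$
By \eqref{eq:scales} and the definition of $T$, the last three terms are negligible with respect to the first one. Hence $|\Delta_{\mu+\theta}(0)|\geq c\rho^{m-1}L^{-n}>T$. This proves that $\cC=\{\mu\}$.

The entry of $W_{S'S}u$ at $\mu+\theta$ now has modulus $|v(\theta)|$. Separating $|\theta|\leq L$ from $|\theta|>L$ and using \eqref{eq:half}, we get
$$
\|y\|\leq 2\|\Delta^{-1}W_{S'S}u\|\leq C(\rho^{1-m}L^n+L^{-s})\leq C\rho^{1-m}L^n .
$$
Since $m\geq 2$ and $L^{2n}\leq\rho^{1/2}$, both $\|y\|$ and \eqref{eq:second} are $O(\rho^{-1/2})$. The first sum in \eqref{eq:form} is now $w\cdot g_\mu+O(1/\rho)$. Finally $F_\cC-\Delta_\mu=-\langle y,W_{S'S}u\rangle$, because $v(0)=0$. This gives \eqref{eq:der2}.
\end{proof}

We have $\pi g_0=0$, so $\{0\}$ is a cluster. Let $f:=F_{\{0\}}$. By \eqref{eq:der2},
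$$
|f(0)|\leq C\rho^{-1/2},\qquad
c\rho^{m-1}\leq\partial_\nu f\leq C\rho^{m-1},\qquad
|\pi\nabla f|\leq C\rho^{-1/2}.
$$
Let $\cD:=\{x\in\nu^\perp:|x|\leq r/2\}$, a ball of dimension $n-1\geq 1$. On $\cD$ we have $|f|\leq C\rho^{-1/2}$. Hence there is a smooth function $\varphi$ on $\cD$ such that
$$
f(z(x))=0\quad\mbox{for } z(x):=x+\varphi(x)\nu,
\qquad |\varphi|+|\nabla\varphi|\leq C\rho^{1/2-m}=o(r).
$$

\begin{claim}\label{claim:mono}
For each cluster $\cC\neq\{0\}$ there is a unit vector $w\in\nu^\perp$ such that the derivative of $x\mapsto F_\cC(z(x))$ in the direction $w$ is at least $c\,\Id$ on $\cD$.
\end{claim}

\begin{proof}
Choose $\mu\in\cC$. By Lemma \ref{lem:base}(ii) we have $|\pi g_\mu|\geq c\rho^{m-2}\geq c$. Let $w:=\pi g_\mu/|\pi g_\mu|$, so that $w\cdot g_\mu=|\pi g_\mu|$. The derivative in question is
$$
\partial_wF_\cC+(\partial_w\varphi)\,\partial_\nu F_\cC .
$$
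By \eqref{eq:der1} we have $\|\partial_\nu F_\cC\|\leq C\rho^{m-1}$, so the second term is $O(\rho^{-1/2})$.

\smallskip\noindent
{\bf Case 1:} $|\pi g_\mu|\geq\rho^{m-1}/T$. By \eqref{eq:der1}, the derivative is bounded below by $\rho^{m-1}T^{-1}(1-C/T)-C\rho^{-1/2}$, which exceeds $1$.

\smallskip\noindent
{\bf Case 2:} $|\pi g_\mu|<\rho^{m-1}/T$. By \eqref{eq:der2}, the derivative is bounded below by $c-C\rho^{-1/2}$, which exceeds $c/2$.
\end{proof}

Let $\delta:=\rho^{-n-m}$ and let $\cC\neq\{0\}$. By Claim \ref{claim:mono} and the min-max principle, each ordered eigenvalue of $F_\cC(z(x))$ increases at a rate at least $c$ along every chord of $\cD$ parallel to $w$. It therefore lies in $[-\delta,\delta]$ only on a subset of $\cD$ of measure at most $C\delta r^{n-2}$. There are at most $C\rho^n$ such eigenvalues, all clusters taken together, and
$$
C\rho^n\delta\, r^{n-2}=Cr^{n-1}/\rho
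$$
is smaller than the measure of $\cD$. So there is a point $z_*=z(x_*)$ at which $f$ vanishes and no block $F_\cC$ with $\cC\neq\{0\}$ has an eigenvalue in $[-\delta,\delta]$.

Let $z_\pm:=z_*\pm\delta\rho^{-m}\nu$. These points lie in the ball $\{|z|\leq r\}$, and
$$
f(z_+)\geq c\delta/\rho,\qquad f(z_-)\leq-c\delta/\rho .
$$
Between $z_*$ and $z_\pm$ the other blocks change by at most $C\delta/\rho<\delta/2$ in norm. Thus all the eigenvalues of $F^0(z_+)$ and $F^0(z_-)$ have modulus at least $c\delta/\rho$, and $F^0(z_-)$ has exactly one more negative eigenvalue than $F^0(z_+)$.

By \eqref{eq:off} we have $\|F-F^0\|\leq 2M\delta/\rho^2$. Hence $F(z_+)$ and $F(z_-)$ are invertible too, and their numbers of negative eigenvalues differ. It follows that $\det F$ vanishes at some point $z_0$ of the segment $[z_-,z_+]$. By Lemma \ref{lem:schur}, we can take $k_0:=\xi_0+z_0$ and $k_1:=\xi_0+z_+$.
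\end{proof}

\section{Low energies: The case of simple characteristics}

A periodic function $V$ is of \emph{Gevrey class} if $|v(\theta)|\leq C\exp(-|\theta|^\sigma)$ for some $\sigma>0$. This includes the real analytic functions.

\begin{theorem}\label{thm:ac}
Let $P$ be elliptic, and assume that there is $\eta\in\R^n$ such that $\nabla p(\xi+i\eta)\neq 0$ for all $\xi\in\R^n$. If $V$ is real, periodic and of Gevrey class, the spectrum of $P(D)+V$ is purely absolutely continuous.
\end{theorem}

By (F2) and (F3), it is enough to prove the next lemma.

\begin{lemma}\label{lem:complex}
Under the assumptions of Theorem \ref{thm:ac}, for each $\lambda\in\R$ there is $k\in\C^n$ such that $H(k)-\lambda$ is injective.
\end{lemma}

Like Thomas \cite{Th}, we take $\im k$ large, but we do not need all the diagonal entries of $H(k)$ to be large. We use instead that the complex levels of $P$ come arbitrarily close to each other at infinity, so that a tiny change of $k$ acts as a large change of the energy. We then apply Cartan's estimate to a Schur complement, as in \cite{BGS}.

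We need that estimate in the following form, where $\bB(a,R)$ denotes a closed ball of $\C^n$. It is obtained by applying \cite[Chapter I, Theorem 11]{Le} on each complex line through $a$ and integrating in polar coordinates.

\smallskip\noindent
{\bf Cartan's estimate.} \emph{Let $f$ be holomorphic near $\bB(a,6R)$, with $|f(a)|\geq 1$ and $|f|\leq e^K$ on this ball, where $K\geq 1$. Let $0<\kappa<1/2$. Then $\log|f|\geq-C_nK\log(1/\kappa)$ on $\bB(a,R)$, outside a set of volume at most $C_n\kappa^2R^{2n}$.}

\begin{proof}[Proof of Lemma \ref{lem:complex}]
Replacing $P$ by $P-\lambda$, we assume that $\lambda=0$. After decreasing $\sigma$, the function $\omega(\theta):=\exp(|\theta|^\sigma)$ is a weight and $\sigma\leq 1$. Let $\tau$ be large, and let
$$
\Omega:=\{\zeta\in\C^n:\ |\re\zeta|\leq C_1\tau,\ |\im\zeta-\tau\eta|\leq 1\}.
$$
By ellipticity we can fix $C_1$ so that $\Omega$ contains every $\zeta$ with $|\im\zeta-\tau\eta|\leq 1$ and $|P(\zeta)|\leq M$. By the assumption on $p$ and compactness,
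$$
c\tau^{m-1}\leq|\nabla P|\leq C\tau^{m-1}\quad\mbox{on }\Omega .
$$

Fix $\beta$ such that $\sigma\beta>An(m+2)+2$. Let $L_0:=\log\tau$ and $L_{j+1}:=L_j^\beta$. For $j=0,\ldots,N$, define
$$
\ell_j:=L_j^A,\qquad
S_j:=\{\theta\in\Z^n:|\theta|\leq\ell_j^{m+2}\},\qquad
\Lambda_j:=\{\theta\in\Z^n:|\theta|\leq L_{j+1}\}.
$$
All these scales are powers of $\log\tau$, and $L_{j+1}\geq 2\ell_j^{m+2}$. Let $E_j$ be the set of $\zeta\in\Omega$ for which the conclusion of Lemma \ref{lem:sep} holds for $Q=P(\zeta+\cdot)$ with the index $j$. The sets $E_j$ cover $\Omega$. Let $F_j(\zeta)$ be the Schur complement of Lemma \ref{lem:schur} for $k=\zeta$, $\Lambda=\Lambda_j$ and $S=S_j$, wherever that lemma applies.

\begin{claim}\label{claim:cartan}
The matrix $F_j$ is defined on $E_j$. There is a set $Z\subset\C^n$ of volume at most $C\tau^{-n}$ such that, for all $j$ and all $\zeta\in E_j\setminus Z$,
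$$
\|F_j(\zeta)^{-1}\|\leq\exp\big(C|S_j|(\log\tau)^2\big).
$$
\end{claim}

\begin{proof}
Fix $j$ and $\zeta\in E_j$. Write $\ell:=\ell_j$, $Q:=P(\zeta+\cdot)$ and $g:=\nabla P(\zeta)$. Let
$$
R:=2\ell^{m+1}/|g|,\qquad a:=R\,\bar g/|g|,
$$
so that $|a|=R$ and $g\cdot a=2\ell^{m+1}$. For $z\in\bB(0,14R)$ and $\theta\in\Lambda_j$ we have
\begin{equation}\label{eq:shift}
|P(\zeta+z+\theta)-Q(\theta)-g\cdot z|\leq C\tau^{m-2}L_{j+1}R\leq 1 .
\end{equation}

If $\theta\in\Lambda_j\setminus S_j$, then either $|Q(\theta)|>L_{j+1}$ or, by \eqref{eq:sep}, $\re Q(\theta)\geq|\theta|$. In both cases $|Q(\theta)|>\ell^{m+2}$. Since $|g\cdot z|\leq 28\ell^{m+1}$, we get $|P(\zeta+z+\theta)|\geq 2M$. Hence $z\mapsto F_j(\zeta+z)$ is defined and holomorphic for $|z|<14R$, with norm at most $C\tau^m$.

If $\theta\in S_j$, then either $|Q(\theta)|>L_{j+1}$ or, by \eqref{eq:sep}, $\re Q(\theta)\geq-\ell^{m+1}$. In both cases \eqref{eq:shift} gives $|P(\zeta+a+\theta)|\geq 3M$. By Lemma \ref{lem:schur}, all the singular values of $F_j(\zeta+a)$ are at least $M$, so $|\det F_j(\zeta+a)|\geq 1$.

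We apply Cartan's estimate to $\det F_j(\zeta+\cdot)$ on $\bB(a,2R)$, which contains $\bB(0,R)$, with $K=C|S_j|\log\tau$ and $\kappa=\tau^{-n}$. We find
$$
\log|\det F_j|\geq-C|S_j|(\log\tau)^2
$$
on $\bB(\zeta,R)$, outside a set of volume at most $C\tau^{-2n}R^{2n}$. The bound on the inverse follows from $\|F_j^{-1}\|\leq\|F_j\|^{|S_j|-1}/|\det F_j|$.

The radius $R$ is comparable to $R_j:=\ell_j^{m+1}\tau^{1-m}$, uniformly in $\zeta$, and $R_j\leq 1$. The $1$-neighbourhood of $\Omega$ has volume at most $C\tau^n$. So $E_j$ is covered by at most $C\tau^nR_j^{-2n}$ of the balls $\bB(\zeta,R)$, with $\zeta\in E_j$. We take for $Z$ the union of their exceptional sets, for $j=0,\ldots,N$.
\end{proof}

The set $\{k:\re k\in[0,1)^n,\ |\im k-\tau\eta|\leq 1\}$ has a fixed positive volume. Its intersection with $Z+\Z^n$ has volume at most $C\tau^{-n}$. It therefore contains a point $k$ such that $k+\Z^n$ does not meet $Z$.

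Suppose that $H(k)u=0$ for some non-zero $u\in\ell^2(\Z^n)$. Translating $k$ by an integer vector and normalizing, we may assume that $|u_0|=\max_\mu|u_\mu|=1$. The equation of index $0$ gives $|P(k)|\leq M$. Thus $k\in\Omega$, and $k\in E_j\setminus Z$ for some $j$.

Write $S:=S_j$, $S':=\Lambda_j\setminus S_j$ and $S'':=\Z^n\setminus\Lambda_j$. Eliminating $u_{S'}$ from the equations indexed by $\Lambda_j$, we find
$$
F_j(k)\,u_S=-\big(W_{SS''}-W_{SS'}\,G\,W_{S'S''}\big)\,u_{S''}.
$$
The matrix in parentheses has norm $\|\cdot\|_\omega$ at most $2M$, and the distance from $S$ to $S''$ is at least $L_{j+1}/2$. Each entry of the right-hand side thus has modulus at most $2M\exp(-(L_{j+1}/2)^\sigma)$. Since $|S|\leq CL_j^{An(m+2)}$ and $\log\tau\leq L_j$, Claim \ref{claim:cartan} yields
$$
1\leq\|u_S\|\leq\exp\big(CL_j^{An(m+2)+2}-\tfrac12L_j^{\sigma\beta}\big).
$$
By the choice of $\beta$, this is impossible for large $\tau$. Hence $H(k)$ is injective.
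\end{proof}

\end{document}
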